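# Knot types with infinitely many non-destabilizable Legendrian and transverse representatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that, in each knot type, every Legendrian knot with sufficiently negative Thurston–Bennequin invariant destabilizes. Equivalently, each knot should have only finitely many grid diagrams that cannot be monotonically simplified. We give explicit counterexamples, including hyperbolic ones, and we disprove the transverse analogue. We then show that both failures occur in every closed contact 3-manifold. In the overtwisted case the examples are non-loose.

## 1. Introduction

A classification of the Legendrian knots in a knot type starts by listing those that do not destabilize. The following conjecture would make this list finite.

**Conjecture** (Etnyre [Et2, Conjecture 1.1]). *For every null-homologous knot type in a tight contact manifold there is an integer $t$ such that every Legendrian representative with $\operatorname{tb}<t$ destabilizes.*

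In $(S^3,\xi_{\rm std})$, Colin, Giroux and Honda [CGH] proved that each knot type has finitely many representatives with any given $\operatorname{tb}$. So there the conjecture says that each knot type has finitely many non-destabilizable representatives. By Dynnikov and Prasolov [DP1], this is equivalent to each knot having finitely many non-simplifiable grid diagrams. That statement is put forward in [DP2] and [CD], with the aim of extending monotonic simplification from the unknot to all knots.

The best previous results are the following.

- Finiteness holds for the unknot, torus knots and twist knots, among others [EF, EH1, ENV].
- In general, a non-destabilizable representative of $K$ with $\operatorname{tb}<-1$ has $|\operatorname{rot}|\le-\chi(K)$ [Et2].
- Non-destabilizable knots with non-maximal $\operatorname{tb}$ exist [EH3]. They can be arbitrarily far from the maximum *if the knot type is allowed to vary* [ELT]. Hsueh and Kegel [HK] recently deduced the corresponding statement for grid diagrams.
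- In overtwisted manifolds, Chatterjee, Etnyre, Min and Mukherjee [CEMM] determined which knot types have non-loose representatives, that is, representatives with tight complement. They also built infinite families of these. Their families come from Giroux torsion and lie on finitely many lines $\operatorname{tb}\pm\operatorname{rot}=\text{const}$.

We show that the conjecture is false. In the braid group $B_7$, let $\Delta^2$ be the full twist and put

$$\beta=\sigma_3^{-1}\sigma_2\sigma_1\sigma_3\sigma_2\cdot\sigma_5\sigma_4\sigma_6\sigma_5\sigma_4^{-1}.$$

For $n\ge2$ not divisible by $7$, let $K_n$ be the mirror image of the closure of $\beta^{2n}\Delta^{2-2n}$.

**Theorem A.** *For every odd $N\ge13$, the knot $K_n$ has a non-destabilizable Legendrian representative in $(S^3,\xi_{\rm std})$ with*

$$\operatorname{tb}=39n-49-nN,\qquad \operatorname{rot}=0.$$

*It also has a grid diagram of size $nN$ that admits no exchange move and no destabilization. For all sufficiently large $n$, the knot $K_n$ is hyperbolic.*

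For example, $K_2$ has non-destabilizable representatives with $\operatorname{tb}=3,-1,-5,\dots$.

The transverse problem is harder, since a destabilization must be excluded after arbitrarily many negative stabilizations.

**Theorem B.** *Let $W$ be the untwisted positive Whitehead double of the $(2,57)$-cable of $K_2$. For every odd $N\ge29$, the knot $W$ has a non-destabilizable transverse representative in $(S^3,\xi_{\rm std})$ with $\operatorname{sl}=231-8N$.*

**Theorem C.** *Every closed connected contact 3-manifold $(M,\xi)$ contains a null-homologous knot type that has*

1. *non-destabilizable transverse representatives with $\operatorname{sl}\to-\infty$, and*
2. *non-destabilizable Legendrian representatives with $\operatorname{tb}\to-\infty$,*

*all with tight complement.*

Thus the conjecture fails in every closed tight contact 3-manifold. In every closed overtwisted one, a single knot type has non-loose transverse representatives with arbitrarily negative self-linking number.

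The examples consist of two tangles that admit no grid moves, joined by strands spiralling around an annulus. Rotating one tangle lengthens the spiral without changing the knot type. This was suggested by the non-destabilizable Legendrian $\Theta$-graphs of Lambert-Cole and O'Donnol [LO]. Theorems B and C also use the isotopy discretization method of Colin [Co] and Honda [Ho3], as applied to connected sums in [EH2] and to cables in [CEMM].

## 2. Grid diagrams

A *grid diagram* of size $d$ is a set $R\subset(\mathbb Z/d)^2$ with exactly two points in each column and each row. Only the cyclic orders of the columns and rows matter, so we also regard $R$ as a subset of a torus. Joining the points by vertical and horizontal segments, with vertical over horizontal, gives a link $\widehat R$.

Rotating this picture counterclockwise by $45^\circ$ gives the front of a Legendrian link $L_+(R)$ of type $\widehat R$. Rotating it clockwise and switching all crossings gives a Legendrian link $L_-(R)$ of the mirror type. Since $\operatorname{tb}$ is the linking number with a vertical translate of the front, for knots we have

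$$\operatorname{tb}L_+(R)=\operatorname{lk}(R,R+(\varepsilon,\varepsilon)),\qquad \operatorname{tb}L_-(R)=-\operatorname{lk}(R,R+(\varepsilon,-\varepsilon)).\tag{1}$$

We also have the standard identity

$$\operatorname{tb}L_+(R)+\operatorname{tb}L_-(R)=-d.\tag{2}$$

Two columns *interleave* if their four points lie in distinct rows and alternate in the cyclic order. Interleaving of rows is defined in the same way. An *exchange move* swaps two neighbouring columns, or rows, that do not interleave. A *destabilization* requires two neighbouring columns with points in a common row, or two neighbouring rows with points in a common column.

**Theorem 2.1** (Dynnikov–Prasolov [DP1, Corollaries 1 and 3]; see also [HK, Proposition 2.2]).

*(a) If $L_+(R)$ or $L_-(R)$ is Legendrian isotopic to a stabilization, then $R$ admits a destabilization after a sequence of exchange moves.*

*(b) The maximal Thurston–Bennequin invariants of a knot and its mirror sum to minus the minimal grid size of the knot.*

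Call $R$ *rigid* if any two neighbouring columns interleave and any two neighbouring rows interleave. An *$m$-fold blow-up* of $R$ replaces each column and each row by a band of $m$ consecutive ones, and each point of $R$ by an arbitrary $m\times m$ permutation matrix. We allow $m=1$. A blow-up of a blow-up of $R$ is a blow-up of $R$.

**Lemma 2.2.** *If $R'$ is a blow-up of a rigid diagram $R$, then neither $L_+(R')$ nor $L_-(R')$ destabilizes.*

*Proof.* Neighbouring columns of $R'$ from different bands interleave, because $R$ is rigid. Neighbouring columns from the same band have no points in a common row, and swapping them gives another blow-up of $R$. The same holds for rows. So exchange moves preserve the set of blow-ups of $R$, and no diagram in this set admits a destabilization. Apply Theorem 2.1(a). ∎

## 3. Proof of Theorem A

### 3.1. The diagrams

Fix $n\ge2$. Let $G$ be a directed graph on $\{1,\dots,N\}$, without repeated arrows, in which every vertex has total degree two. Define $R(G)\subset(\mathbb Z/nN)^2$ to consist of the points

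$$(jN+a,\ jN+b)\quad\text{and}\quad((j+1)N+b,\ jN+a),$$

for all $j\in\mathbb Z/n$ and all arrows $a\to b$. This is a grid diagram.

For odd $N\ge13$, let $G_N$ be the union of the following two directed paths from $3$ to $N-2$:

$$3\to1\to4\to2\to5\to7\to\cdots\to N-4\to N-1\to N-3\to N\to N-2,$$

$$3\to6\to8\to\cdots\to N-5\to N-2.$$

The dots denote steps $a\to a+2$. Put $R_N=R(G_N)$.

**Lemma 3.1.** *The diagram $R_N$ is rigid.*

*Proof.* For $1\le a\le N$, the points of row $a$ lie in the columns

$$E(a)=\{c: c\to a\}\cup\{b+N: a\to b\}.$$

The other rows are given by $E(a+N)=E(a)+N$. The points of column $a$ lie in the rows $E(a)-N$. So it suffices to check that $E(a)$ and $E(a+1)$ interleave for $1\le a\le N$. The values are:

| $a$ | $E(a)$ |
|---|---|
| $1$ | $3,\ N+4$ |
| $2$ | $4,\ N+5$ |
| $3$ | $N+1,\ N+6$ |
| $4$ | $1,\ N+2$ |
| $5$ | $2,\ N+7$ |
| $6$ | $3,\ N+8$ |
| $7\le a\le N-6$ | $a-2,\ N+a+2$ |
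| $N-5$ | $N-7,\ 2N-2$ |
| $N-4$ | $N-6,\ 2N-1$ |
| $N-3$ | $N-1,\ 2N$ |
| $N-2$ | $N-5,\ N$ |
| $N-1$ | $N-4,\ 2N-3$ |
| $N$ | $N-3,\ 2N-2$ |
| $N+1$ | $N+3,\ 2N+4$ |

For each $a$, the pairs $E(a)$ and $E(a+1)$ consist of four distinct integers that alternate. These integers differ by less than $2N\le nN$, so they remain distinct and alternating modulo $nN$. ∎

### 3.2. The knot type

Let $D(G)$ be the following link diagram in the annulus $(\mathbb R/2n\mathbb Z)\times\mathbb R$, with coordinates $(x,z)$. For each $i\in\mathbb Z/2n$ and each arrow $a\to b$, draw the segment from $(i,a)$ to $(i+1,b)$. At a crossing, the segment of smaller slope passes over, as in a Legendrian front.

**Lemma 3.2.** *The link of $R(G)$ is the satellite of the unknot with pattern $D(G)$ and framing $1-n$. Translating $R(G)$ slightly in the direction $(1,1)$ corresponds to translating $D(G)$ vertically.*

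*Proof.* We use the usual join model of the link of a grid diagram. Write $S^3=C_0*C_1$, where $C_0=C_1=\mathbb R/n\mathbb Z$. Its points are $[\theta,\varphi,t]$, with $t=0$ giving $\theta\in C_0$ and $t=1$ giving $\varphi\in C_1$. The link of $R\subset C_0\times C_1$ is the union of the arcs $t\mapsto[\theta,\varphi,t]$ over $(\theta,\varphi)\in R$.

Place the column and the row numbered $jN+a$ at $j+\varepsilon a$, with $\varepsilon$ small. The Hopf flow

$$h_z[\theta,\varphi,t]=[\theta+z,\varphi+z,t]$$

has orbit space $S^2$, with coordinates $(t,\varphi-\theta)$.

The staircase $\gamma=\{(j,j),(j+1,j):j\in\mathbb Z/n\}$ is a diagram of the unknot. Thicken its $2n$ arcs to a cyclic chain of lunes as follows. For $0\le t\le1$, $|v|\le1/4$ and $y=t(1-t)v$, put

$$A(2j+t,y)=[\,j-tv,\ j+(1-t)v,\ t\,],$$

$$A(2j+1+t,y)=[\,j+1+(1-t)v,\ j-tv,\ 1-t\,].$$

These lunes project to $S^2$ by $(t,v)\mapsto(t,v)$ and $(t,v)\mapsto(1-t,-1-v)$. All these projections are embeddings, with the same orientation. Near their common tip, two consecutive lunes project to sectors that meet only at a pole.

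At each tip, extend this section of the Hopf bundle from the two sectors to a small disc. This extends $A$ to an embedded annulus around $\widehat\gamma$ that is everywhere a local section of the flow. Hence $\Psi(x,y,z)=h_zA(x,y)$ embeds an unknotted solid torus when $z$ ranges over a short interval.

The arcs of $R(G)$ belonging to an arrow $a\to b$ are the images under $\Psi$ of

$$t\longmapsto\big(i+t,\ \varepsilon t(1-t)(b-a),\ \varepsilon(a+t(b-a))\big),\qquad i\in\mathbb Z/2n.$$

Projecting to $(x,z)$ and rescaling gives the segments of $D(G)$. At a crossing, the $y$-coordinates are ordered by slope. So all crossings between strands directed towards increasing $x$ have the same sign $\eta$. The statement about translation is clear from the definition of $\Psi$.

It remains to find $\eta$ and the framing $f$ of the $z$-direction. The front $L_+(\gamma)$ has no crossings and $2n-2$ cusps, so (1) gives $f=1-n$.

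For $\eta$, apply the construction to the graph $1\rightleftarrows2$. The resulting diagram is the union of $\gamma+(\varepsilon,2\varepsilon)$ and $\gamma+(2\varepsilon,\varepsilon)$. Its linking number is $f+n$ by (1) and (2), and is $f+\eta n$ by the annular picture. Thus $\eta=1$, as claimed. ∎

**Lemma 3.3.** *For every odd $N\ge13$, the link $\widehat R_N$ is the closure of $\beta^{2n}\Delta^{2-2n}$.*

*Proof.* The diagram $D(G_N)$ is the $2n$-fold cover of a diagram in $(\mathbb R/\mathbb Z)\times\mathbb R$. We work in this quotient, since isotopies lift.

There are ten crossings. Five lie in $z<4$: the segment $3\to1$ passes over $2\to5$ and $1\to4$, and the segment $4\to2$ passes over $3\to6$, $2\to5$ and $1\to4$. The other five are their images under the symmetry $(x,z)\mapsto(-x,N+1-z)$.

In the band $9/2\le z\le N-7/2$, the diagram consists of two disjoint arcs, each meeting every horizontal circle once. The tangles below and above the band do not depend on $N$, apart from a vertical translation. The matching of their endpoints does not depend on $N$ either. Increasing $N$ by two only adds one turn to the two connecting arcs, and rotating the upper tangle undoes this. So the link type is independent of $N$.

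To identify it, orient the diagram so that the first path of $G_N$ runs forward in $x$. The only backward part is the second path, traversed from $N-2$ down to $3$. It passes under $N-1\to N-3$, then under $4\to2$, and has no other crossings.

In the lower tangle, slide this backward strand to the left along $4\to2$. It then descends while moving forward, passes under $4\to2$, and continues as $3\to1$. With strands numbered from the bottom, the tangle is now the 4-braid $\sigma_3^{-1}\sigma_2\sigma_1\sigma_3\sigma_2$. Its three lower strands close up around the annulus. The fourth enters from above and leaves upwards. By symmetry, the upper tangle becomes $\sigma_5\sigma_4\sigma_6\sigma_5\sigma_4^{-1}$ on strands $4,\dots,7$.

Compress each braid into a short range of $x$. Rotate the upper tangle until the ascending connecting arc is short and the upper braid directly follows the lower one. The descending arc then runs forward around the annulus, and the diagram is the closure of $\beta$. Now apply Lemma 3.2. ∎

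The permutation of $\beta$ is a 7-cycle, so $\widehat R_N$ is a knot when $7\nmid n$.

### 3.3. Completion of the proof

By Lemmas 2.2, 3.1 and 3.3, $L_-(R_N)$ is a non-destabilizable representative of $K_n$. The reflection of $R_N$ in a vertical line is a rigid diagram of $K_n$.

*Classical invariants.* Each of the $2n$ periods of $D(G_N)$ has eight positive crossings, two negative crossings and two cusps. The winding number is $7$. By (1) and Lemma 3.2,

$$\operatorname{tb}L_+(R_N)=2n(8-2-1)+49(1-n)=49-39n.$$

So (2) gives $\operatorname{tb}L_-(R_N)=39n-49-nN$.

The map $(u,v)\mapsto(v+N,u)$ preserves $R_N$. It acts on $D(G_N)$ by $x\mapsto x+1$, so it preserves the orientation of the knot. Up to a cyclic permutation of the grid, it reflects the front of $L_-(R_N)$ in a horizontal line, which exchanges up and down cusps. Hence $\operatorname{rot}=0$.

*Hyperbolicity.* The outermost curves of a reducing system for $\beta$ would partition the seven punctures into equal blocks of size between $2$ and $6$. So $\beta$ is irreducible.

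If $\beta$ were periodic, it would be conjugate to a power of $\sigma_1\cdots\sigma_6$, since its permutation is a 7-cycle. Then $K_n$ would be a torus knot or the unknot. For those knots all non-maximal Legendrian representatives destabilize [EF, EH1], contrary to what we just proved.

So $\beta$ is pseudo-Anosov, and its mapping torus $X$ is hyperbolic by Thurston's theorem. Up to orientation, the complement of $K_n$ is a Dehn filling of the outer cusp of the $2n$-fold cyclic cover of $X$. The filling curve projects to a curve on a fixed cusp torus of $X$ that has degree $2n$ over the base circle. Its length therefore tends to infinity with $n$. The $2\pi$-theorem [BH] and Thurston's hyperbolization theorem show that $K_n$ is hyperbolic for large $n$. ∎

## 4. Proof of Theorem B

We show that a transverse Whitehead double determines its Legendrian companion. The companion will be a cable of one of the knots above. The cabling lets us control tori with more than two dividing curves.

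### 4.1. Facts about solid tori

All solid tori in this section lie in $(S^3,\xi_{\rm std})$ and have convex boundary. Their dividing slope $s(V)$ is measured as meridian/longitude in the Seifert framing. It is finite, by tightness. A *core* of $V$ is a knot isotopic in $V$ to the central circle. We write $\nu(L)$ for a standard neighbourhood of a Legendrian knot $L$.

We use the classification of tight solid tori and thickened tori [Ho1], summarized in [CEMM, §2], and in particular the following facts.

**(S1)** If $V'\subset V$ are concentric, then $s(V')\le s(V)$. A solid torus with two dividing curves of integer slope $\tau$ is $\nu(L)$ for some $L$ with $\operatorname{tb}L=\tau$. Any Legendrian core of it with $\operatorname{tb}=\tau-1$ is a stabilization of $L$.

**(S2)** Convex tori that are isotopic in the complement of a knot are related there by a finite sequence of bypass attachments [Ho3]. A bypass changes the slope only if there are two dividing curves. In that case the new torus has two dividing curves and a Farey-adjacent slope.

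**(S3)** Suppose $V$ has $2m$ dividing curves of integer slope $\tau$. Then $V$ is contactomorphic to $D^2\times S^1$ with an $S^1$-invariant structure whose fibres have slope $\tau$. The Legendrian fibres lie over a system $\Gamma$ of $m$ disjoint arcs. The isotopy class of $\Gamma$ is a complete invariant of the structure relative to the boundary. Any Legendrian core $C$ with $\operatorname{tb}C=\tau$ is a fibre in some such model, because $V\setminus\nu(C)$ is non-rotative. See [Ho1, §5], [Ho2, §4] and [Gi].

Let $L_{p,q}$ denote the ruling curve of slope $q/p$ on $\partial\nu(L)$, and write $S_\pm$ for stabilization. We need one theorem on cables.

**(S4)** [CEM, Theorem 1.7] Suppose $q/p>\overline{\operatorname{tb}}(K)+1$ is not an integer. Every Legendrian representative of the $(p,q)$-cable of $K$ is $S_+^kS_-^l(L_{p,q})$, with $0\le k,l<p$, for a unique Legendrian isotopy class $L$ of type $K$. The integers $k,l$ are determined by $\operatorname{tb}$ and $\operatorname{rot}$.

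### 4.2. The companion

If $\operatorname{tb}L=\tau$, write $L(m)=L_{m,m\tau+1}$. Its front consists of $m$ vertical translates of the front of $L$, with the braid $\sigma_1\cdots\sigma_{m-1}$ inserted once.

If $L=L_\pm(R)$, then $L(m)=L_\pm(R')$ for a blow-up $R'$ of $R$. To obtain $R'$, take $m$ translates of $R$ in the direction $(1,\pm1)$, and change the permutation matrix at one corner that is not a cusp of the front.

Now take $n=2$, so that $\operatorname{tb}L_+(R_N)=-29$. Let $R_N'$ be a 2-fold blow-up with $L_+(R_N')=L_+(R_N)(2)$. This knot has $\operatorname{tb}=4(-29)+1=-115$ and is the $(2,-57)$-cable of the mirror of $K_2$. Put

$$\Lambda=L_-(R_N'),\qquad \tau=\operatorname{tb}\Lambda=115-4N.$$

Then $\Lambda$ represents the $(2,57)$-cable of $K_2$. We assume $N\ge29$, so that $\tau<0$.

Theorem 2.1(b) gives $\overline{\operatorname{tb}}(K_2)\le29-2=27$. So (S4) applies to this cable.

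**Lemma 4.1.** *Suppose $V$ has a core Legendrian isotopic to $\Lambda$. Then $s(V)=\tau$, and every Legendrian core of $V$ with $\operatorname{tb}=\tau$ is Legendrian isotopic to $\Lambda$ in $S^3$.*

*Proof.* We may assume that $\Lambda$ itself is a core, so $s(V)\ge\tau$.

Suppose $s(V)>\tau$. For large $m$, the layer $V\setminus\nu(\Lambda)$ begins with a basic slice with slopes $\tau$ and $\tau+1/m$. The ruling curve $\Lambda(m)$ on its inner boundary is then a stabilization of a Legendrian divide on its outer boundary [CEMM, Lemma 2.11]. But $\Lambda(m)$ comes from a blow-up of $R_N$, so this contradicts Lemma 2.2. Hence $s(V)=\tau$.

Choose a model as in (S3) in which $\Lambda$ is a fibre. By (S3), any other Legendrian core with $\operatorname{tb}=\tau$ is carried to a Legendrian fibre by a contactomorphism of $V$ fixing the boundary. This map extends by the identity to $S^3$, where it is contact isotopic to the identity [El1].

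Fibres over the same arc of $\Gamma$ are Legendrian isotopic. It therefore suffices to prove the following. If fibres $C,C'$ lie over arcs $c,c'$ adjacent to the same region $\rho$ of $D^2\setminus\Gamma$, and $C$ is isotopic to $\Lambda$, then so is $C'$.

The fibres $C$ and $C'$ have equal $\operatorname{tb}$. They also have equal $\operatorname{rot}$, as one sees using an $S^1$-invariant trivialization of $\xi$ on $V$.

Over $\rho$, the contact structure is the kernel of $d\theta+\lambda$, where $d\lambda$ is an area form with infinite area near $\Gamma$. Choose a disc $P\subset\rho$ whose area equals the length of the fibre. The torus $\partial P\times S^1$ is then foliated by Legendrian cores with $\operatorname{tb}=\tau-1$. Let $Q$ be one of them.

Enlarge $P$ to a disc meeting $\Gamma$ in a single subarc of $c$. The solid torus over this disc is a standard neighbourhood of $C$. By (S1), $Q$ is a stabilization of $C$. Likewise $Q$ is a stabilization of $C'$, and the two signs agree because the rotation numbers agree.

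By Lemma 2.2, $C$ does not destabilize. So (S4) gives $C=L_{2,57}$ for some $L$. Since $C'$ has the same classical invariants, $C'=L'_{2,57}$ for some $L'$. Thus

$$S_\pm(L_{2,57})=Q=S_\pm(L'_{2,57}).$$

Uniqueness in (S4) gives $L=L'$, and so $C'$ is isotopic to $C$. ∎

### 4.3. The Whitehead double

Call $V$ a *companion torus* for a knot $J$ of type $W$ if the core of $V$ is the $(2,57)$-cable of $K_2$ and $J\subset V$ is the untwisted positive Whitehead pattern.

Any two companion tori are isotopic in the complement of $J$. Indeed, the Whitehead link is hyperbolic, so $\partial V$ bounds the JSJ piece adjacent to $J$.

**Lemma 4.2.** *Let $J$ be a transverse knot of type $W$ with companion torus $V$.*

*(a) If $s(V)=\tau$, then $\operatorname{sl}J\le2\tau+1$.*

*(b) If $V$ is obtained from a solid torus of slope $\tau$ by an inward bypass that changes the slope, then $\operatorname{sl}J\le2\tau-1$.*

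*Proof.* For $t\ge-1$, the $t$-twisted positive Whitehead double of the unknot has maximal self-linking number $-2t-1$ [ENV]. (The values $t=-1,0,1$ give the right-handed trefoil, the unknot and the figure-eight knot.)

Suppose that $e\colon V\to(S^3,\xi_{\rm std})$ is a contact embedding with unknotted image, taking the framing $f\le1$ of $V$ to the Seifert framing. Then $e(J)$ is the $(-f)$-twisted double of the unknot. Since $J$ bounds a surface inside $V$,

$$\operatorname{sl}J=\operatorname{sl}e(J)\le2f-1.\tag{3}$$

(a) Use the model (S3). If $\Gamma$ has more than one arc, choose a boundary-parallel one. In an added collar of $D^2$, join one of its endpoints to the adjacent endpoint of another arc. Repeating this embeds $(D^2,\Gamma)$ in a disc with a single arc. So $V$ embeds in a standard neighbourhood of the $\operatorname{tb}=-1$ unknot, with slope $\tau$ going to $-1$. Apply (3) with $f=\tau+1$.

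(b) By (S2), the larger torus is a standard neighbourhood, and $V$ has two dividing curves of slope $\tau-1/m$ for some $m\ge1$. The torus $V$ contains a standard neighbourhood of slope $\tau-1$. The rest of $V$ lies in a single basic slice with slopes $\tau-1$ and $\tau$. So all signs in its Farey path agree, and $V$ is universally tight.

Every universally tight solid torus with two dividing curves of slope $-1/m$ occurs as an unknotted solid torus in $(S^3,\xi_{\rm std})$. To see this, perturb the appropriate torus $|z_1|=\text{const}$; the two orientations of the core give the two signs. So (3) applies with $f=\tau$. ∎

*Proof of Theorem B.* The Legendrian Whitehead double of $\Lambda$ lies in $\nu(\Lambda)$. It is $\tau$-twisted and has $\operatorname{tb}=1$ and $\operatorname{rot}=0$. Insert $-\tau$ positive full twists between its two parallel strands. This adds $-2\tau$ negative crossings to the front and no cusps. The transverse push-off $J_N$ of the result has type $W$ and companion torus $\nu(\Lambda)$, and

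$$\operatorname{sl}J_N=2\tau+1=231-8N.$$

We claim that every convex companion torus for $J_N$ has a core Legendrian isotopic to $\Lambda$, and hence has slope $\tau$ by Lemma 4.1. This holds for $\nu(\Lambda)$. By (S2), it suffices to show that it passes from $V$ to a companion torus $V'$ obtained by one bypass.

- If the bypass is outward, $V'$ contains the given core of $V$.
- If it is inward, Lemma 4.2(b) shows that the slope does not change. So $V'$ has a Legendrian core with $\operatorname{tb}=\tau$. This is also a core of $V$, and so it is isotopic to $\Lambda$ by Lemma 4.1.

This proves the claim.

Now suppose $J_N$ were a stabilization of $J'$. Choose a convex companion torus $V$ for $J'$ and perform the stabilization inside it. After an ambient contact isotopy, $V$ is a companion torus for $J_N$. So $s(V)=\tau$ by the claim. But $\operatorname{sl}J'=2\tau+3$, contradicting Lemma 4.2(a). ∎

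## 5. Proof of Theorem C

By an *overtwisted disc* we mean an embedded disc with Legendrian boundary along which the contact and disc framings agree. Call a transverse knot $T$ *firm* if

- $T$ is not a stabilization, and
- every overtwisted disc transverse to $T$, with boundary disjoint from $T$, meets $T$ at least twice.

A firm knot has tight complement. The knots $J_N$ are firm, since $\xi_{\rm std}$ is tight.

We use the following bounds for knots with tight complement [Et1]. If $F$ is a Seifert surface, then

$$\operatorname{sl}\le-\chi(F),\qquad -|\operatorname{tb}|+|\operatorname{rot}|\le-\chi(F).\tag{4}$$

**Lemma 5.1.** *Every closed connected contact 3-manifold contains a null-homologous firm knot.*

*Proof.* By [CH], $\xi$ is supported by an open book with connected binding $B$ and right-veering pseudo-Anosov monodromy $h$. Its fractional Dehn twist coefficient is positive [HKM, I]. For large $d$, the coefficient of $h^d$ is at least $1$, so $h^d$ supports a tight structure [HKM, II]. This is the $d$-fold cyclic contact branched cover along $B$.

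An overtwisted disc meeting $B$ at most once would lift to an overtwisted disc in this cover. So no such disc exists.

If $B$ were a stabilization of $B'$, then $B'$ would also have tight complement. Since $\operatorname{sl}B=-\chi(\text{page})$, the knot $B'$ would violate (4). ∎

**Lemma 5.2.** *If $T_1\subset M_1$ and $T_2\subset M_2$ are firm, then $T=T_1\#T_2$ has tight complement in $M_1\#M_2$ and is not a stabilization.*

*Proof.* Call a separating convex sphere $\Sigma$ *admissible* if it meets $T$ in two points $p_\pm$ and is standard near each of them. Standard means that there are coordinates in which $\xi=\ker(dz+r^2d\theta)$, the knot is the $z$-axis, and $\Sigma=\{z=0\}$. The points $p_\pm$ are elliptic singularities of opposite signs.

We may take the transverse contact vector field to be a constant multiple of $\partial_z$ near $p_\pm$. Then $\Sigma$ has arbitrarily thin invariant neighbourhoods $\Sigma\times\mathbb R$ meeting $T$ in $\{p_\pm\}\times\mathbb R$. Giroux flexibility and Legendrian realization replace $\Sigma$ by a graph in such a neighbourhood, and the graph still meets $T$ exactly twice. There are two cases.

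1. If the dividing set is disconnected, we can Legendrian realize a curve disjoint from it and from $p_\pm$. This curve bounds two overtwisted discs, and one of them meets $T$ at most once.
2. If the dividing set is connected, we can make the characteristic foliation standard, with $p_\pm$ as its only singularities. We then cut along $\Sigma$ and cap each side with a standard ball containing its transverse diameter. This expresses $T$ as a connected sum.

Call $\Sigma$ *good* if case 2 holds and the summands are contactomorphic to $(M_1,T_1)$ and $(M_2,T_2)$. The original summing sphere $\Sigma_0$ is good.

*Claim. Every admissible sphere obtained from $\Sigma_0$ by a smooth isotopy preserving $T$ is good.*

Subdivide the isotopy, insert parallel copies, and perturb. This gives a finite sequence of admissible spheres in which consecutive ones are disjoint and cobound a product meeting $T$ in two product arcs. So suppose that $\Sigma$ is good and that the next sphere $\Sigma'$ lies, say, on its $M_1$ side.

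Regard $\Sigma'$ as a sphere in $M_1$. There it bounds a ball meeting $T_1$ in an unknotted arc. Case 1 is impossible because $T_1$ is firm. Cutting along $\Sigma'$ therefore gives

$$(M_1,T_1)=(M_1',T_1')\,\#\,(S^3,\xi',U),$$

where $U$ is a transverse unknot.

The complement of $U$ is tight. Indeed, the capping ball can be shrunk towards a point of $U$ by a contact isotopy preserving $U$. So an overtwisted disc missing $U$ could be moved out of the cap, and would then lie in $M_1\setminus T_1$.

There are no non-loose transverse unknots [CEMM, Theorem 1.1], so $\xi'$ is tight. By [El2], $U$ is the standard transverse unknot stabilized $j\ge0$ times. Then $T_1$ is $T_1'$ stabilized $j$ times, which forces $j=0$. The summands determined by $\Sigma'$ are thus $T_1'\cong T_1$ and $U\#T_2\cong T_2$. This proves the claim.

Suppose an overtwisted disc misses $T$. Shrink it off $\Sigma_0$ by a smooth isotopy fixing $T$, and apply the inverse isotopy to $\Sigma_0$. After a perturbation we obtain a good sphere disjoint from the disc. The disc then lies in some $M_i\setminus T_i$, which is impossible.

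Suppose $T$ is a stabilization. The stabilization takes place in a ball meeting $T$ in an unknotted arc. Shrinking this ball along $T$ gives, in the same way, a good sphere disjoint from it. Then $T_1$ or $T_2$ is a stabilization, which is again impossible. ∎

*Proof of Theorem C.* Take $B$ from Lemma 5.1, and take infinitely many $J_N$ of the same oriented knot type. The knots

$$T_N=B\#J_N\subset(M,\xi)\#(S^3,\xi_{\rm std})=(M,\xi)$$

all have the same null-homologous knot type. By Lemma 5.2, they have tight complement and do not destabilize. Compute classical invariants using the boundary sum $F$ of a page and a fixed Seifert surface of $W$. Then

$$\operatorname{sl}T_N=\operatorname{sl}B+\operatorname{sl}J_N+1\longrightarrow-\infty.$$

This proves part 1.

For part 2, take $N$ so large that $\operatorname{sl}T_N<\chi(F)$. Let $L$ be any Legendrian knot whose positive transverse push-off is $T_N$. Its complement is tight, since an overtwisted disc missing $L$ would miss a nearby push-off. Also,

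$$\operatorname{tb}L-\operatorname{rot}L=\operatorname{sl}T_N.$$

If $\operatorname{tb}L\ge0$, then (4) gives $\operatorname{sl}T_N\ge\chi(F)$, which is false. So $\operatorname{tb}L<0$, and (4) gives $\operatorname{tb}L+\operatorname{rot}L\le-\chi(F)$. Hence

$$2\operatorname{tb}L\le\operatorname{sl}T_N-\chi(F).\tag{5}$$

Among all such $L$, choose $L_N$ with maximal $\operatorname{tb}$. It is not a negative stabilization, because negative stabilization preserves the push-off. It is not a positive stabilization, because $T_N$ does not destabilize. By (5), $\operatorname{tb}L_N\to-\infty$. ∎

## References

- [BH] S. Bleiler and C. Hodgson, *Spherical space forms and Dehn filling*, Topology 35 (1996).
- [CD] M. Chernavskikh and I. Dynnikov, *Rectangular diagrams of foliations*, arXiv:2508.07732.
- [CEM] A. Chakraborty, J. Etnyre and H. Min, *Cabling Legendrian and transverse knots*, J. Symplectic Geom. 20 (2022); arXiv:2012.12148.
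- [CEMM] R. Chatterjee, J. Etnyre, H. Min and A. Mukherjee, *Existence and construction of non-loose knots*, arXiv:2310.04908.
- [CGH] V. Colin, E. Giroux and K. Honda, *Finitude homotopique et isotopique des structures de contact tendues*, Publ. Math. IHÉS 109 (2009).
- [CH] V. Colin and K. Honda, *Stabilizing the monodromy of an open book decomposition*, Geom. Dedicata 132 (2008).
- [Co] V. Colin, *Chirurgies d'indice un et isotopies de sphères dans les variétés de contact tendues*, C. R. Acad. Sci. Paris 324 (1997).
- [DP1] I. Dynnikov and M. Prasolov, *Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions*, Trans. Moscow Math. Soc. (2013); arXiv:1206.0898.
- [DP2] I. Dynnikov and M. Prasolov, *An algorithm for comparing Legendrian knots*, Int. Math. Res. Not. (2026); arXiv:2309.05087.
- [EF] Y. Eliashberg and M. Fraser, *Topologically trivial Legendrian knots*, J. Symplectic Geom. 7 (2009).
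- [EH1] J. Etnyre and K. Honda, *Knots and contact geometry I*, J. Symplectic Geom. 1 (2001).
- [EH2] J. Etnyre and K. Honda, *On connected sums and Legendrian knots*, Adv. Math. 179 (2003).
- [EH3] J. Etnyre and K. Honda, *Cabling and transverse simplicity*, Ann. of Math. 162 (2005).
- [El1] Y. Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier 42 (1992).
- [El2] Y. Eliashberg, *Legendrian and transversal knots in tight contact 3-manifolds*, in Topological Methods in Modern Mathematics (1993).
- [ELT] J. Etnyre, D. LaFountain and B. Tosun, *Legendrian and transverse cables of positive torus knots*, Geom. Topol. 16 (2012).
- [ENV] J. Etnyre, L. Ng and V. Vértesi, *Legendrian and transverse twist knots*, J. Eur. Math. Soc. 15 (2013).
- [Et1] J. Etnyre, *On knots in overtwisted contact structures*, Quantum Topol. 4 (2013).
- [Et2] J. Etnyre, *Neighborhoods of transverse knots and destabilizations*, arXiv:2512.15651.
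- [Gi] E. Giroux, *Structures de contact sur les variétés fibrées en cercles au-dessus d'une surface*, Comment. Math. Helv. 76 (2001).
- [HK] C.-S. Hsueh and M. Kegel, *Monotone simplification of grid diagrams*, arXiv:2612.09626.
- [HKM] K. Honda, W. Kazez and G. Matić, *Right-veering diffeomorphisms of compact surfaces with boundary*, I: Invent. Math. 169 (2007); II: Geom. Topol. 12 (2008).
- [Ho1] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).
- [Ho2] K. Honda, *On the classification of tight contact structures II*, J. Differential Geom. 55 (2000).
- [Ho3] K. Honda, *Gluing tight contact structures*, Duke Math. J. 115 (2002).
- [LO] P. Lambert-Cole and D. O'Donnol, *Planar Legendrian Θ-graphs*, preprint (2016).
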